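\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\eps}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HHH}{\mathcal{H}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Entropy of birational surface maps]{Topological entropy of birational surface maps via dimension theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the topological entropy of every bimeromorphic self-map of a compact K\"ahler surface is the logarithm of its dynamical degree. This was known under quantitative conditions on the points of indeterminacy, such as that of Bedford and Diller. We use a counting bound and a Gibbs-type estimate to show that a dynamically defined Hausdorff measure is positive. On an algebraically stable model we also obtain horseshoes of almost maximal entropy and the exponential growth rate of saddle points.
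\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}

By theorems of Gromov \cite{Gro} and Yomdin \cite{Yom}, the topological entropy of a holomorphic self-map of a compact K\"ahler manifold is the logarithm of its largest dynamical degree. For meromorphic maps, Dinh and Sibony \cite{DS} proved that the upper bound persists. The lower bound can fail. Guedj \cite{Gue} gave counterexamples, and conjectured that equality holds whenever one dynamical degree is strictly larger than the others.

This paper is concerned with bimeromorphic maps $f$ of surfaces. Such a map has one nontrivial dynamical degree $\lambda=\lambda(f)$. For a birational map of the plane it is $\lim(\deg f^n)^{1/n}$. The obstacle to a lower bound is that the derivative is unbounded near the indeterminacy set $I^+$ of $f$, and the orbit of the indeterminacy set $I^-$ of $f^{-1}$ can come extremely close to $I^+$. Bedford and Diller \cite{BD05} control these approaches by assuming that
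\begin{equation}\label{eqn:BD}
\sum_{n\geq 0}\lambda^{-n}\,|\log d(f^n(I^-),I^+)|<\infty .
\end{equation}
We show that no assumption of this kind is needed to compute the entropy (see \S\ref{sec:setting} for definitions).

\begin{thma}\label{thm:A}
Let $f$ be a bimeromorphic self-map of a compact K\"ahler surface. Then
\[
\htop(f)=\log\lambda(f).
\]
If $\lambda(f)>1$, then for every $\eps>0$ there is an ergodic invariant probability measure that gives no mass to points or curves and has entropy greater than $\log\lambda(f)-\eps$.
\end{thma}

In particular, the entropy of these maps is a bimeromorphic invariant. Every such map becomes algebraically stable after finitely many blow-ups, and on a stable model we can say more. Let $\mathrm{SP}_n$ be the set of saddle fixed points of $f^n$ along whose orbit $f$ is a local biholomorphism.

\begin{thma}\label{thm:B}
Suppose in addition that $f$ is algebraically stable and $\lambda>1$. For every $\eps>0$ there is a compact, transitive, locally maximal hyperbolic set $H$, near which $f$ is a biholomorphism, with $\htop(f|_H)>\log\lambda-\eps$. Moreover,
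\[
\varlimsup_{n\to\infty}\frac1n\log\#\mathrm{SP}_n=\log\lambda,
\]
and the saddle points are not contained in a finite union of curves.
\end{thma}

\begin{remark}\label{rmk:known}
Under \eqref{eqn:BD}, Bedford and Diller constructed a mixing hyperbolic measure, and Dujardin \cite{Duj} proved that it has entropy $\log\lambda$ and describes the distribution of saddle points. Diller, Dujardin, and Guedj \cite{DDG} work under a weaker finite energy condition. Jonsson and Reschke \cite{JR} verified the Bedford--Diller condition for maps defined over number fields. Over $\CC$ it can fail; see \cite{Buf} and the discussion in \cite{JR}. Without extra hypotheses, Xie \cite{Xie} proved Zariski density of periodic points on projective surfaces, with no claim of hyperbolicity.

To our knowledge, the equality in Theorem \ref{thm:A} was open in general. Where the results above apply, they give more than ours do, namely a measure whose entropy is exactly $\log\lambda$. We do not prove that such a measure always exists.
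\end{remark}

The last step of the proof parallels an argument of Climenhaga and Day \cite{CD23}. Building on Bowen's description of entropy as a dimension \cite{Bow}, they construct dynamical Hausdorff measures on a shift space and prove positivity from counting bounds alone, by refining an arbitrary cover to one of uniform length. In \cite{CD26} this let them remove a condition on recurrence to singularities from the theory of the measure of maximal entropy for Sinai billiards. Condition \eqref{eqn:BD} plays a similar role for birational maps. We use their mechanism for positivity, with areas in place of numbers of words, but not their product construction. The new ingredient is a counting bound for the orbits that avoid small holes around $I^+\cup I^-$.

The argument has the following parts.
\begin{itemize}
\item \S\ref{sec:hausdorff}, Theorems \ref{thm:gibbs} and \ref{thm:positive}: a Gibbs-type estimate, and a condition for the Hausdorff measure to be positive.
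\item \S\ref{sec:scaling}, Theorem \ref{thm:scaling}: the surviving area scales as in cohomology, up to the flux into the holes.
\item \S\ref{sec:scaling}, Theorem \ref{thm:flux}: the flux is controlled by the surviving area at a much earlier time.
\item \S\ref{sec:counting}, Theorem \ref{thm:counting}: the surviving area grows almost like $\lambda^n$.
\end{itemize}

\subsection{Description of setting}\label{sec:setting}

Let $X$ be a compact connected surface with K\"ahler form $\omega$ and distance $d$. Let $f$ be a bimeromorphic self-map and $g=f^{-1}$. The indeterminacy sets $I^+$ of $f$ and $I^-$ of $g$ are finite. Put $X_0=X$, and let $X_n$ be the open set of points $x$ such that none of $x,f(x),\dots,f^{n-1}(x)$ lies in $I^+$.

The \emph{topological entropy} $\htop(f)$ is the entropy of the shift on the closure in $X^{\NN}$ of the set of orbits of points of $\bigcap_nX_n$. Equivalently, it is given by counting $(n,\eps)$-separated subsets of $\bigcap_nX_n$. The \emph{dynamical degree} is $\lambda=\lim\|(f^n)^*\|^{1/n}$, where $(f^n)^*$ acts on $H^{1,1}(X,\RR)$. By \cite{DS},
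\begin{equation}\label{eqn:upper}
\htop(f)\leq\log\lambda .
\end{equation}

The map is \emph{algebraically stable} if $(f^n)^*=(f^*)^n$ on $H^{1,1}(X,\RR)$ for all $n$. We use three results of Diller and Favre \cite{DF}.
\begin{itemize}
\item There is a finite composition of point blow-ups $\hat X\to X$ such that the lift of $f$ is algebraically stable. The lift has the same dynamical degree.
\item If $f$ is algebraically stable, then $g^n(I^+)\cap I^-=\emptyset$ for all $n\geq0$. Thus $I^+\cap I^-=\emptyset$, and every $g^n$ is holomorphic near $I^+$.
\item If $f$ is algebraically stable and $\lambda>1$, then $\lambda$ is a simple eigenvalue of $f^*$ with a nef eigenvector, and the other eigenvalues have modulus at most $1$.
\end{itemize}

Let $\HHH$ be the space of real harmonic $(1,1)$-forms, with a fixed norm. It contains $\omega$. Let $M\colon\HHH\to\HHH$ represent $f^*$. For $\alpha\in\HHH$ we have
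\begin{equation}\label{eqn:gamma}
f^*\alpha=M\alpha+dd^c\gamma_\alpha,
\qquad
|\gamma_\alpha|\leq C\|\alpha\|\big(1+|\log d(\cdot,I^+)|\big),
\end{equation}
where $\gamma_\alpha$ is smooth off $I^+$. (If $I^+$ is empty, omit the logarithm.) Indeed, on a resolution of $f$ the form $f^*\alpha-M\alpha$ is cohomologous to a real combination of exceptional curves over $I^+$. Hence $\gamma_\alpha$ is a smooth function plus a combination of logarithms of norms of their defining sections.

A function $\psi$ is \emph{$b\omega$-psh} if it is locally the sum of a plurisubharmonic (psh) function and a smooth one, and $dd^c\psi\geq-b\omega$. The maximum of two $b\omega$-psh functions is $b\omega$-psh.

\subsection{Hausdorff measures and conditions for positivity}\label{sec:hausdorff}

Given a compact set $Y\subset X\setminus I^+$, consider the compact sets
\[
Y_n:=\{x\in X_n: f^j(x)\in Y\text{ for }0\leq j<n\},
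\qquad
Y_\infty:=\bigcap_{n\geq1}Y_n .
\]
For $x\in X_n$, the Bowen ball $B_n(x,r)$ is the set of $x'\in X_n$ with $d(f^jx,f^jx')<r$ for $0\leq j\leq n$. The \emph{Hausdorff measure} of $Y_\infty$ with exponent $\tau$ at scale $r$ is
\[
m_{\tau,r}(Y_\infty):=\lim_{N\to\infty}\inf\Big\{\sum_ie^{-n_i\tau}:
Y_\infty\subset\bigcup_iB_{n_i}(x_i,r),\ x_i\in Y_\infty,\ n_i\geq N\Big\}.
\]
If $\tau>\htop(f|_{Y_\infty})$, then covers given by minimal spanning sets show that $m_{\tau,r}(Y_\infty)=0$.

In place of partition sums we use
\[
V_n(Z):=\int_Z(f^n)^*\omega\wedge\omega,\qquad Z\subset X_n.
\]
On the projective plane, $V_n(Z)$ is the average over lines $L$ of the area of $f^n(L\cap Z)$. The next two results are proved in \S\ref{sec:gibbs-pf}. The first is a form of Yomdin's theorem on local volume growth \cite{Yom}, which has a short proof for holomorphic maps.

\begin{theorem}\label{thm:gibbs}
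Given a compact $Y\subset X\setminus I^+$ and $\eps>0$, there are $r,Q>0$ such that $V_n(B_n(x,r))\leq Qe^{\eps n}$ for all $n\geq1$ and $x\in Y_n$.
\end{theorem}

\begin{theorem}\label{thm:positive}
Let $Y\subset X\setminus I^+$ be compact, and suppose that there are $c>0$ and $\rho>1$ with $V_n(Y_n)\geq c\rho^n$ for all $n\geq 1$. Then for every $0<\tau<\log\rho$ there is $r>0$ with $m_{\tau,r}(Y_\infty)\geq1$. In particular, $\htop(f|_{Y_\infty})\geq\log\rho$.
\end{theorem}

\subsection{Construction of the holes}\label{sec:holes}

For the rest of this section and in \S\S\ref{sec:scaling-pf}--\ref{sec:counting-pf}, we assume that $f$ is algebraically stable and $\lambda>1$.

\begin{definition}\label{def:terminal}
On each periodic orbit of $g$ that meets $I^+$, select one point of $I^+$. A point $p\in I^+$ is \emph{terminal} if it is selected, or if $g^n(p)\notin I^+$ for all $n\geq1$.
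\end{definition}

Since $I^+$ is finite, every other point of $I^+$ is mapped to a terminal point by a positive iterate of $g$. Given a large number $A$, assign to each $p\in I^+\cup I^-$ the \emph{depth}
\[
D_p:=\begin{cases}
A&\text{if $p\in I^+$ is terminal},\\
2A&\text{if $p\in I^+$ is not terminal},\\
A^2&\text{if }p\in I^-.
\end{cases}
\]
Fix holomorphic coordinates $z$ centered at each of these points, whose closed unit balls are disjoint. Fix a smooth $\zeta\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[3/2,\infty)$. Define $\eta\colon X\to[0,1]$ by
\[
\eta:=\zeta\big(-D_p^{-1}\log|z|\big)\quad\text{in the chart at }p,
\]
and $\eta:=1$ elsewhere. Thus $\eta$ vanishes on $\{|z|\leq e^{-3D_p/2}\}$ and equals $1$ on $\{|z|\geq e^{-D_p}\}$. Put
\[
W_0:=1,\qquad W_n:=\prod_{j=0}^{n-1}(\eta\circ f^j)^2 .
\]
By induction, $W_n$ is smooth with compact support in $X_n$, and we extend it by zero. The \emph{surviving area} is $s_n:=\Lambda_n(\omega)$, where
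\[
\Lambda_n(\alpha):=\int W_n\,(f^n)^*\alpha\wedge\omega,\qquad\alpha\in\HHH .
\]

Let $\Omega_p$ be the nonnegative form equal to $dd^c(D_p|z|^{1/D_p})$ on $\{0<|z|<e^{-D_p}\}$ and to zero elsewhere. Its integral over a curve roughly counts the branches of the curve that enter the hole at $p$. The \emph{flux} and the \emph{accumulated flux} at time $n$ are
\[
F_n:=\sum_pF_n^p,\quad\text{where }
F_n^p:=\frac A{D_p}\int W_n\,(f^n)^*\Omega_p\wedge\omega,
\qquad
E_n:=\Big(\sum_{j=0}^n\sqrt{F_j}\Big)^2 .
\]

\subsection{Scaling under dynamics}\label{sec:scaling}

Without holes we would have $\Lambda_{n+1}(\alpha)=\Lambda_n(M\alpha)$. The following two results, proved in \S\ref{sec:scaling-pf} and \S\ref{sec:flux-pf}, control the error.

\begin{theorem}\label{thm:scaling}
There is $C_1>0$ such that for all sufficiently large $A$, all $n\geq0$, and all $\alpha\in\HHH$,
\[
|\Lambda_{n+1}(\alpha)-\Lambda_n(M\alpha)|\leq C_1\|\alpha\|E_n .
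\]
\end{theorem}

\begin{theorem}\label{thm:flux}
There are $C_2>0$ and $N_0\geq1$ with the following property. Given a positive multiple $N$ of $N_0$ and $\delta>0$, for all sufficiently large $A$ we have
\begin{align}
F_n&\leq\delta&&\text{for }0\leq n<N,\label{eqn:flux-early}\\
F_{m+N}&\leq C_2N(s_m+E_m)&&\text{for }m\geq0.\label{eqn:flux-late}
\end{align}
\end{theorem}

The idea behind \eqref{eqn:flux-late} is that the multiplicity of a curve at a point is at most a constant times its degree. If $g^N$ is a local biholomorphism at $p$, then the multiplicity of $f^{m+N}(L)$ at $p$ equals that of $f^m(L)$ at $g^N(p)$. It is therefore $O(\lambda^m)$, which is much smaller than the degree $\lambda^{m+N}$. This holds however close the orbit of $I^-$ comes to $I^+$.

Holes have boundaries, so we must adapt this argument to pieces of curves. The logarithmic scale in the definition of $\eta$ makes this possible. The potentials that we use have size $O(A)$, and differentiating $\eta$ twice gains a factor $1/A$.

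\subsection{The counting bound}\label{sec:counting}

In \S\ref{sec:counting-pf} we combine the last two theorems to prove the following.

\begin{theorem}\label{thm:counting}
Let $f$ be algebraically stable and $1<\rho<\lambda$. There are $c>0$ and a compact set $Y\subset X\setminus(I^+\cup I^-)$ such that $V_n(Y_n)\geq c\rho^n$ for all $n\geq1$.
\end{theorem}

The induction used there is of Golod--Shafarevich type \cite{GS}, as in the counting of words that avoid a few long forbidden words.

\section{Applications}\label{sec:applications}

\subsection{Algebraically stable maps}

We first deduce Theorem \ref{thm:B}. Fix $0<\eps<\log\lambda$, and choose $\rho<\lambda$ with $\log\rho>\log\lambda-\eps$. Let $Y$ be given by Theorem \ref{thm:counting}. By Theorem \ref{thm:positive} and the variational principle, there is an ergodic measure $\nu$ on $Y_\infty$ with
\begin{equation}\label{eqn:nu}
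h_\nu(f)>\log\lambda-\eps>0 .
\end{equation}
It is supported on the compact set $K:=\bigcap_nf^n(Y_\infty)$, which satisfies $f(K)=K$. Both $f$ and $g$ are holomorphic near $K$, so $f$ is a biholomorphism between two neighborhoods of $K$.

\begin{lemma}\label{lem:curves}
Let $K\subset X\setminus(I^+\cup I^-)$ be compact with $f(K)=K$. An ergodic measure $\nu$ on $K$ with positive entropy gives no mass to points or curves.
\end{lemma}

\begin{proof}
The measure has no atoms, because its entropy is positive. Suppose that $\nu(Z)>0$ for an irreducible curve $Z$. Since $Z$ meets $K$, the strict transform of $Z$ under each $f^n$ is an irreducible curve, of measure at least $\nu(Z)$. Distinct irreducible curves meet in a null set, so two of these transforms coincide.

Thus some $f^j$ preserves an irreducible curve of positive measure, and induces an automorphism of its normalization. Automorphisms of compact Riemann surfaces have zero entropy. On the other hand, every ergodic component of $\nu$ for $f^j$ has entropy $jh_\nu(f)>0$. This is a contradiction.
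\end{proof}

The measure $\nu$ in \eqref{eqn:nu} has two Lyapunov exponents, each of real multiplicity two. Ruelle's inequality for $f$ and for $g$ shows that one is positive and the other negative.

We now use Katok's theorem \cite{Kat,KM,ACW}: if $\nu$ is an ergodic measure with positive entropy and no zero exponents for a $C^2$ diffeomorphism, then every neighborhood of $\supp\nu$ contains transitive locally maximal hyperbolic sets with entropy arbitrarily close to $h_\nu$. The proof only involves the map near $\supp\nu$. This gives the set $H$.

The periodic points of $H$ are saddles, they are dense in $H$, and their upper exponential growth rate is $\htop(f|_H)$. As $\eps$ is arbitrary, we get $\varlimsup\frac1n\log\#\mathrm{SP}_n\geq\log\lambda$. The opposite inequality holds because the number of isolated fixed points of $f^n$ is at most $\lambda^{n+o(n)}$ \cite{DNT}. Finally, $H$ carries an ergodic measure of positive entropy, so by Lemma \ref{lem:curves} it is not contained in a finite union of curves. This proves Theorem \ref{thm:B}.

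\subsection{Arbitrary models}

We now prove Theorem \ref{thm:A}. By \eqref{eqn:upper} we may assume that $\lambda>1$. Let $\pi\colon\hat X\to X$ be a composition of blow-ups such that the lift $\hat f$ is algebraically stable. Let $\nu$ be a measure for $\hat f$ as in \eqref{eqn:nu}.

By Lemma \ref{lem:curves}, almost every orbit avoids $\pi^{-1}(I^+)$ and the exceptional curves of $\pi$. Hence $\pi$ is an isomorphism of measure-preserving systems from $(\hat f,\nu)$ to $(f,\pi_*\nu)$, and $\pi_*\nu$ gives no mass to points or curves. The measure $\pi_*\nu$ lifts to the compact space of orbits, so the variational principle there gives
\[
\htop(f)\geq h_{\pi_*\nu}(f)>\log\lambda-\eps .
\]
Together with \eqref{eqn:upper}, this proves Theorem \ref{thm:A}.

\section{Scaling of the surviving area in Theorem \ref{thm:scaling}}\label{sec:scaling-pf}

All of our area estimates rest on the following inequality of Chern--Levine--Nirenberg type. The point of the formulation is that $a_j$ involves only the cutoffs imposed before time $j$.

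\begin{lemma}\label{lem:parts}
Let $X=U_0\supset U_1\supset\dots\supset U_n$ be open sets. For $0\leq j<n$, let $\eta_j\colon U_j\to[0,1]$ be smooth, and suppose that $W_{j+1}:=(\eta_0\cdots\eta_j)^2$ has compact support in $U_{j+1}$. Let $\Theta_j$ be nonnegative measurable $(1,1)$-forms on $U_j$ such that, almost everywhere,
\[
d\eta_j\wedge d^c\eta_j\leq\Theta_j,\qquad-\Theta_j\leq dd^c\eta_j\leq\Theta_j .
\]
Put $W_0=1$ and $a_j:=\int W_j\Theta_j\wedge\omega$. If $\psi$ is locally integrable on $U_n$ and $|\psi|\leq R$ on $\supp W_n$, then
\[
\Big|\int W_n\,dd^c\psi\wedge\omega\Big|\leq4R\Big(\sum_{j<n}\sqrt{a_j}\Big)^2 .
\]
\end{lemma}

\begin{proof}
Since $\omega$ is closed, the integral equals $\int\psi\,dd^cW_n\wedge\omega$. Write $P_j:=\prod_{i\neq j}\eta_i$, so that $P_j^2\leq W_j$. On $U_n$ we have
\[
dd^cW_n=2\sum_jP_j^2\big(\eta_j\,dd^c\eta_j+d\eta_j\wedge d^c\eta_j\big)
+4\sum_{i\neq j}P_iP_j\,d\eta_i\wedge d^c\eta_j .
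\]
Wedge with $\omega$. The $j$th term of the first sum contributes total variation at most $4a_j$. The form $d\eta_i\wedge d^c\eta_j\wedge\omega$ is the inner product of the two gradients times a fixed volume form. By Cauchy--Schwarz, the $(i,j)$ term of the second sum contributes at most $4\sqrt{a_ia_j}$. Adding these bounds proves the lemma.
\end{proof}

In this section and the next, $C$ denotes a constant depending only on $f$ and the fixed choices above. Constants written $C_N$ may also depend on $N$. None of them depends on $A$, $m$, or $n$.

Write $h=\log|z|$ and $D=D_p$ in the chart at $p$. Then $dd^ch\geq0$, and on $\{0<|z|<e^{-D}\}$ we have
\[
\Omega_p=e^{h/D}\big(dd^ch+D^{-1}dh\wedge d^ch\big)
\geq\frac1{4D}|z|^{1/D-2}\,dd^c|z|^2 .
\]
Where $\eta$ is not locally constant, $e^{h/D}\geq e^{-3/2}$. Setting $\Theta:=\sum_p\Omega_p/D_p$, we obtain from the chain rule that, almost everywhere,
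\begin{equation}\label{eqn:Theta}
d\eta\wedge d^c\eta\leq C\Theta,\qquad
\pm dd^c\eta\leq C\Theta,\qquad
(1-\eta^2)\,\omega\leq C\Theta .
\end{equation}

Apply Lemma \ref{lem:parts} with $U_j=X_j$, $\eta_j=\eta\circ f^j$, and $\Theta_j=C(f^j)^*\Theta$. Then $a_j=CF_j/A$. It follows that if $\psi$ is smooth near $\supp\eta$, or is $b\omega$-psh for some $b$, and $|\psi|\leq R$ on $\supp\eta$, then
\begin{equation}\label{eqn:parts}
\Big|\int W_{n+1}\,dd^c(\psi\circ f^n)\wedge\omega\Big|\leq C\,\frac RA\,E_n .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
By \eqref{eqn:gamma},
\begin{align*}
\Lambda_{n+1}(\alpha)-\Lambda_n(M\alpha)
={}&-\int W_n\,(f^n)^*\big((1-\eta^2)M\alpha\big)\wedge\omega\\
&+\int W_{n+1}\,dd^c(\gamma_\alpha\circ f^n)\wedge\omega .
\end{align*}
We have $\pm M\alpha\leq C\|\alpha\|\omega$, so by \eqref{eqn:Theta} the first term is at most $C\|\alpha\|F_n/A$ in absolute value. Near each point of $I^+$, the support of $\eta$ lies in $\{|z|\geq e^{-3A}\}$. Hence $|\gamma_\alpha|\leq C\|\alpha\|A$ on $\supp\eta$, and \eqref{eqn:parts} bounds the second term by $C\|\alpha\|E_n$. Since $F_n\leq E_n$, the theorem follows.
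\end{proof}

\section{Flux into the holes; proof of Theorem \ref{thm:flux}}\label{sec:flux-pf}

It suffices to prove both estimates for each $F_n^p$ separately. Choose $N_0$ so large that every non-terminal point of $I^+$ reaches a terminal point under $g$ in at most $N_0$ steps. We also require $N_0$ to be a multiple of twice the period of every $g$-periodic point of $I^+$. Let $N$ be a positive multiple of $N_0$. Throughout this section, $A$ is taken large in terms of $N$.

By cutting off the logarithm in a chart, we find for each $y\in X$ a $C_0\omega$-psh function $\ph_y\leq0$, smooth off $y$, with $|\ph_y-\log d(\cdot,y)|\leq C_0$. Here $C_0$ is independent of $y$. For $y\in I^+\cup I^-$ we arrange that $\ph_y=\log|z|$ near $y$.

The next lemma reduces \eqref{eqn:flux-late} to the construction of a potential.

\begin{lemma}\label{lem:dominate}
Let $p\in I^+\cup I^-$. Suppose that $\psi$ is $b\omega$-psh on $X$, that $|\psi|\leq R$ on $\supp\eta$, and that
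\begin{equation}\label{eqn:dominate}
(f^N)^*\Omega_p\leq2(b\omega+dd^c\psi)\quad\text{on }\{W_N>0\}.
\end{equation}
Then for all $m\geq0$,
\[
F_{m+N}^p\leq\frac A{D_p}\Big(2bs_m+C\,\frac RA\,E_m\Big).
\]
\end{lemma}

\begin{proof}
We have $W_{m+N}=W_m\cdot(W_N\circ f^m)\leq W_{m+1}$. The current $b(f^m)^*\omega+dd^c(\psi\circ f^m)$ is positive on $X_m$, and $f^m$ is a local biholomorphism off a null set. Therefore
\[
\int W_{m+N}\,(f^{m+N})^*\Omega_p\wedge\omega
\leq2\int W_{m+1}\big(b(f^m)^*\omega+dd^c(\psi\circ f^m)\big)\wedge\omega .
\]
Now use $W_{m+1}\leq W_m$ and \eqref{eqn:parts}.
\end{proof}

In \eqref{eqn:dominate} the right side is a positive current, and the left side is a form with measurable coefficients. So it is enough to check the inequality on an open set outside which the left side vanishes almost everywhere.

\subsection{Points of $I^-$}

Let $p\in I^-$, so that $D_p=A^2$, and put $\chi:=A^2\exp(\ph_p/A^2)$. Then $0\leq\chi\leq A^2$, the function $\chi$ is $C_0\omega$-psh, and $dd^c\chi=\Omega_p$ in the punctured hole at $p$. Hence $\Omega_p\leq C_0\omega+dd^c\chi$. For $n<N$ this gives
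\[
F_n^p\leq\frac1A\int_X(f^n)^*(C_0\omega+dd^c\chi)\wedge\omega\leq\frac{C_N}A,
\]
because the integral depends only on cohomology classes. This proves \eqref{eqn:flux-early} for $p$.

The difference $(f^*)^N\omega-(f^N)^*\omega$ is a positive current supported on curves. By algebraic stability it has zero class, so it vanishes. Iterating \eqref{eqn:gamma}, we obtain
\[
(f^N)^*\omega=M^N\omega+dd^c\Gamma,
\qquad
\Gamma:=\sum_{j=0}^{N-1}\gamma_{M^{N-1-j}\omega}\circ f^j .
\]
Thus $\Gamma$ agrees almost everywhere with a $C_N\omega$-psh function. In particular $\Gamma\leq C_N$. By \eqref{eqn:gamma}, we also have $\Gamma\geq-C_NA$ on $\supp W_N$.

Let $\Psi:=C_0\Gamma+\chi\circ f^N$. Then
\[
C_0M^N\omega+dd^c\Psi=(f^N)^*(C_0\omega+dd^c\chi)\geq(f^N)^*\Omega_p .
\]
Choose $b=b(N)$ such that $C_0M^N\omega\leq b\omega$, such that $C_0\Gamma\leq b$, and such that $C_0\Gamma>-bA$ on $\supp W_N$. The function $\psi:=\max(\Psi,-bA)$ is $b\omega$-psh. It equals $\Psi$ on $\{W_N>0\}$, so \eqref{eqn:dominate} holds. For $A\geq b+1$ we have $|\psi|\leq2A^2$, and Lemma \ref{lem:dominate} gives
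\[
F_{m+N}^p\leq\frac1A\big(2bs_m+2CAE_m\big)\leq C(s_m+E_m).
\]

\subsection{The first $N$ steps at points of $I^+$}

Let $p\in I^+$ and $n<N$. Since $g^n$ is holomorphic near $p$, a change of variables gives
\[
F_n^p\leq\int\Omega_p\wedge(g^n)^*\omega
\leq C_N\int\Omega_p\wedge dd^c|z|^2\leq C_Ne^{-2A}.
\]
This proves \eqref{eqn:flux-early} for $p$.

\subsection{Holes that are never reached}

Suppose that $p\in I^+$ is not terminal, and that $p'=g^i(p)$ is terminal with $1\leq i\leq N_0$. The map $g^i$ is Lipschitz near $p$. It therefore sends the ball $\{|z|<e^{-2A}\}$ at $p$ into the ball $\{|z|<e^{-3A/2}\}$ at $p'$, where $\eta=0$. If $n\geq i$ and $f^n(x)$ lies in the first ball, then $f^{n-i}(x)$ lies in the second, so $W_n(x)=0$. Hence $F_n^p=0$ for all $n\geq N$.

Next suppose that $p$ is terminal and has period $j$ under $g$, and that the derivative of $g^j$ at $p$ is nilpotent. Then $|z\circ g^{2j}|\leq C|z|^2$ near $p$. So $g^{2j}$ sends $\{|z|<e^{-A}\}$ into $\{|z|<e^{-3A/2}\}$, and again $F_n^p=0$ for all $n\geq N$.

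\subsection{The remaining terminal points}

Let $p$ be any other terminal point. Let $G$ be the germ of $g^N$ at $p$, and let $y=G(p)$.

\begin{lemma}\label{lem:normal}
There are holomorphic coordinates $(\xi_1,\xi_2)$ centered at $p$ and $(w_1,w_2)$ centered at $y$ in which
\[
G(\xi_1,\xi_2)=(\xi_1,\xi_1^k\xi_2),\qquad0\leq k\leq CN .
\]
If $k>0$, then $y=p$.
\end{lemma}

\begin{proof}
If $p$ is not periodic, then for every $n\geq0$ the map $g$ is holomorphic at $g^n(p)$ and $f$ is holomorphic at $g^{n+1}(p)$. So $G$ is a local biholomorphism and we take $k=0$.

Suppose that $p$ has period $j$, and let $G_1$ be the germ of $g^j$ at $p$. Then $y=p$. If $G_1$ is invertible we again take $k=0$. Otherwise its derivative has rank one and is not nilpotent, so the derivative of $G$ also has rank one. Choose the coordinate $w_1$ so that $\xi_1:=w_1\circ G$ has nonzero differential at $p$, and complete both to coordinate systems. Then $G(\xi_1,t)=(\xi_1,\beta(\xi_1,t))$ for some holomorphic $\beta$.

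A bimeromorphic map contracts each of its critical curves. So $\xi_1$ is constant on every branch of $\{\partial_t\beta=0\}$ through $p$. Hence $\partial_t\beta=\xi_1^ku$ for some $k\geq 1$ and some $u$ with $u(p)\neq0$. Put $\xi_2:=\int_0^tu\,dt$, and replace $w_2$ by $w_2-\beta(w_1,0)$. This gives the normal form, and $k$ is the order of vanishing of the Jacobian of $G$ at $p$.

The same argument applies to $G_1$. Its Jacobian is $\xi^{k_1}$ times a unit, where $\{\xi=0\}$ is a smooth curve that $G_1$ contracts to $p$. This curve is tangent to the kernel of the derivative. The image of the derivative is not the kernel, so $\xi\circ G_1$ has nonzero differential at $p$. Since $\xi\circ G_1$ vanishes on $\{\xi=0\}$, it equals $\xi$ times a unit. The chain rule now gives $k=k_1N/j$.
\end{proof}

We construct the potential for Lemma \ref{lem:dominate} in three steps. Fix $0<r<1$, depending on $N$, such that both coordinate systems are defined on closed bidiscs of radius $r$, and the bidisc at $p$ lies in $\{|z|<1\}$. The constants $c,c'$ below depend on $N$ but not on $A$.

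\smallskip\noindent\textsc{Step 1: Change of coordinates.}
Let $h=\log|z|$ and $h'=\log\max(|\xi_1|,|\xi_2|)$. The difference $h-h'$ is bounded on the bidisc at $p$. Choose $c>0$ so large that $h-c<2h'$ near the boundary of the bidisc. On $\{|\xi_1|<r\}\times\CC$, define
\[
\tilde h:=\begin{cases}\max(h-c,\,2h')&\text{if }|\xi_2|<r,\\2h'&\text{if }|\xi_2|\geq r.\end{cases}
\]
This function is psh, and it equals $h-c$ near $p$. Moreover $\tilde h\leq0$ when $|\xi_2|\leq1$.

\smallskip\noindent\textsc{Step 2: A potential near $y$.}
Let $\kappa(t)=A(e^{t/A}-1)$ for $t\leq0$ and $\kappa(t)=t$ for $t\geq0$. This function is convex and increasing, and $\kappa(t)\geq\max(t,-A)$. On the bidisc $U$ of radius $r$ at $y$, put
\[
\Phi(w_1,w_2):=\kappa\big(\tilde h(w_1,w_2/w_1^k)\big)+2k\log|w_1| .
\]
If $k=0$, then $\Phi$ is psh on $U$ and $-A\leq\Phi\leq0$.

If $k>0$, then $\Phi$ is psh on $U\setminus\{w_1=0\}$. It equals $2\log|w_2|$ where $|w_2|>|w_1|^k$, and it is nonpositive elsewhere. So it extends to a nonpositive psh function on $U$.

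In both cases, the inequalities $\kappa(t)\geq t$ and $\tilde h\geq2h'$ give
\begin{equation}\label{eqn:Phi}
\Phi\geq2\log\max(|w_1|^{k+1},|w_2|)\geq(2k+2)\log\max(|w_1|,|w_2|).
\end{equation}

\smallskip\noindent\textsc{Step 3: A potential on $X$.}
Choose $c'>0$ so large that $-c'<(2k+3)\ph_y$ near the boundary of $U$. Define
\[
\psi:=\begin{cases}\max\big(\Phi-c',\,(2k+3)\ph_y\big)&\text{on }U,\\(2k+3)\ph_y&\text{on }X\setminus U.\end{cases}
\]
Then $\psi\leq0$, and $\psi$ is $b\omega$-psh with $b=(2k+3)C_0\leq CN$. By \eqref{eqn:Phi}, $\psi=\Phi-c'$ on a neighborhood of $y$ that does not depend on $A$.

If $k=0$, then $|\psi|\leq A+C_N\leq2A$ everywhere. If $k>0$, then $y=p$, and on $\supp\eta$ we have $|\psi|\leq(2k+3)|\ph_p|\leq2(2k+3)A$. In either case $|\psi|\leq CNA$ on $\supp\eta$.

\smallskip
It remains to check \eqref{eqn:dominate}. Up to a null set, $(f^N)^*\Omega_p$ is carried by the open set $G(\{|z|<e^{-A},\ \xi_1\neq0\})$, on which $f^N$ is the inverse of $G$. For large $A$, on this set we have
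\[
\psi=Ae^{-c/A}|z\circ f^N|^{1/A}-A-c'+2k\log|w_1| .
\]
Thus $dd^c\psi=e^{-c/A}(f^N)^*\Omega_p$ there. Once $e^{-c/A}\geq\frac12$, this gives \eqref{eqn:dominate}. Lemma \ref{lem:dominate} yields $F_{m+N}^p\leq CN(s_m+E_m)$, which completes the proof of Theorem \ref{thm:flux}.

\section{Growth of the surviving area in Theorem \ref{thm:counting}}\label{sec:counting-pf}

Put $\mu=\sqrt\lambda$. We may assume that $\mu<\rho<\lambda$. Write $\HHH=\RR\theta\oplus\HHH'$, where $\theta\neq0$ represents a nef class, $M\theta=\lambda\theta$, and $\HHH'$ is $M$-invariant. The spectral radius of $M$ on $\HHH'$ is at most $1$, so $\HHH'$ has a norm in which $\|M\|\leq\mu$.

Let $t_n:=\Lambda_n(\theta)$, and let $u_n$ be the dual norm of the restriction of $\Lambda_n$ to $\HHH'$. The numbers $t_0=\int\theta\wedge\omega>0$ and $u_0$ do not depend on $A$. By Theorem \ref{thm:scaling}, there is $C_3\geq1$, independent of $A$, such that
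\begin{equation}\label{eqn:recursion}
t_{n+1}\geq\lambda t_n-C_3E_n,\qquad u_{n+1}\leq\mu u_n+C_3E_n .
\end{equation}
We enlarge $C_3$ so that also
\begin{equation}\label{eqn:compare}
|t_n|\leq C_3s_n,\qquad s_n\leq C_3(|t_n|+u_n).
\end{equation}
This is possible because $\pm\theta\leq C\omega$ and $\omega\in\HHH$.

Now choose the parameters in the following order. Put
\[
b:=\max(1,u_0/t_0),\qquad
\delta':=C_3^{-1}\min(1,\lambda-\rho,\rho-\mu),\qquad
\delta:=\delta'(1-\rho^{-1/2})^2 .
\]
Choose a multiple $N$ of $N_0$ such that
\begin{equation}\label{eqn:N}
C_2N\big(C_3(1+b)+1\big)\rho^{-N}\leq\delta .
\end{equation}
Finally, use Theorem \ref{thm:flux} to choose $A$ so that \eqref{eqn:flux-late} holds and $F_n\leq\delta t_0$ for $n<N$.

We prove by induction on $n$ that
\begin{equation}\label{eqn:induction}
t_n\geq\rho t_{n-1}\ \ (\text{if }n\geq1),\qquad u_n\leq bt_n,\qquad F_n\leq\delta t_n .
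\end{equation}
The case $n=0$ holds by our choices. Suppose that \eqref{eqn:induction} holds up to $n$. Then for every $m\leq n$,
\[
E_m\leq\delta t_m\Big(\sum_{i\geq0}\rho^{-i/2}\Big)^2=\delta't_m .
\]
By \eqref{eqn:recursion},
\[
t_{n+1}\geq(\lambda-C_3\delta')t_n\geq\rho t_n,
\qquad
u_{n+1}\leq(\mu b+C_3\delta')t_n\leq b\rho t_n\leq bt_{n+1}.
\]
If $n+1<N$, then $F_{n+1}\leq\delta t_0\leq\delta t_{n+1}$. Otherwise, put $m=n+1-N$. We have $t_m\leq\rho^{-N}t_{n+1}$, so \eqref{eqn:flux-late}, \eqref{eqn:compare}, and \eqref{eqn:N} give
\[
F_{n+1}\leq C_2N(s_m+E_m)\leq C_2N\big(C_3(1+b)+1\big)t_m\leq\delta t_{n+1}.
\]
This completes the induction.

Let $Y:=\supp\eta$, a compact subset of $X\setminus(I^+\cup I^-)$. Since $0\leq W_n\leq1$ and $\supp W_n\subset Y_n$, we conclude that
\[
V_n(Y_n)\geq s_n\geq C_3^{-1}t_n\geq C_3^{-1}t_0\,\rho^n .
\]
This proves Theorem \ref{thm:counting}.

\section{Positivity of the Hausdorff measure}\label{sec:gibbs-pf}

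In this section $Y\subset X\setminus I^+$ is an arbitrary compact set, and constants may depend on $Y$. Fix $L\geq2$ such that $\|Df\|\leq L$ on a neighborhood of $Y$.

\subsection{Proof of Theorem \ref{thm:gibbs}}

For each $y\in X$ choose a holomorphic chart $z_y$ centered at $y$. We can do this so that the charts have a uniform size, $|z_y|$ is uniformly comparable to $d(y,\cdot)$, and $dd^c|z_y|^2$ is uniformly comparable to $\omega$.

Fix $\ell\geq1$ and put $T=f^\ell$. The constants $C,C'$ below do not depend on $\ell$ or $r$. If $r$ is small enough in terms of $\ell$, then for every $y\in Y_\ell$ the map $T$ is holomorphic on $\{|z_y|<2r\}$, and it satisfies $|z_{Ty}\circ T|\leq CL^\ell r$ there.

Let $x\in Y_{n\ell}$, and write $z_j$ for the chart at $T^j(x)$, $0\leq j\leq n$. Put $U_0=X$ and
\[
U_j:=\{x':|z_i(T^ix')|<2r\text{ for }0\leq i<j\}.
\]
On $U_j$ define $\eta_j:=\zeta(|z_j\circ T^j|/r)$, where $\eta_0$ is extended by zero outside the chart. For $j\geq1$, the function
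\[
\psi_j:=\log\big(1+r^{-2}|z_j\circ T^j|^2\big)
\]
is smooth and psh on $U_j$, and $0\leq\psi_j\leq C\ell$. Where $|z_j\circ T^j|\leq2r$, we have
\begin{equation}\label{eqn:FS}
r^{-2}(T^j)^*\omega\leq C\,dd^c\psi_j .
\end{equation}

The hypotheses of Lemma \ref{lem:parts} therefore hold with $\Theta_0=Cr^{-2}\omega$ and $\Theta_j=C\,dd^c\psi_j$ for $j\geq1$. We now use $W_j$ and $a_j$ for the quantities in that lemma. Applying it to $\psi_j$ gives
\[
a_j=C\int W_j\,dd^c\psi_j\wedge\omega\leq C'\ell\Big(\sum_{i<j}\sqrt{a_i}\Big)^2
\qquad(1\leq j\leq n).
\]
By induction, $\sum_{i\leq j}\sqrt{a_i}\leq\sqrt{a_0}\,(1+\sqrt{C'\ell})^j$. Note that $a_0\leq Cr^{-2}$.

On $B_{n\ell}(x,r/C)$ we have $W_n=1$, and \eqref{eqn:FS} holds with $j=n$. Hence
\[
V_{n\ell}\big(B_{n\ell}(x,r/C)\big)\leq Cr^2a_n\leq C\big(1+\sqrt{C'\ell}\big)^{2n}.
\]
Choose $\ell$ so that $(1+\sqrt{C'\ell})^2\leq e^{\eps\ell}$. This proves the theorem at times divisible by $\ell$. The other times cost a factor of at most $L^{2\ell}$, which we absorb into $Q$.

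\subsection{Proof of Theorem \ref{thm:positive}}

As in \cite[\S3]{CD23}, we refine a given cover to a uniform length and then apply the counting bound. Fix $0<\eps<\log\rho-\tau$, and choose $r$ so that Theorem \ref{thm:gibbs} holds with radius $2r$.

Suppose that $m_{\tau,r}(Y_\infty)<1$. Bowen balls are open and $Y_\infty$ is compact, so there is a finite cover of $Y_\infty$ by balls $B^i=B_{n_i}(x_i,r)$ with $n_i\geq1$ and
\[
S:=\sum_ie^{-n_i\tau}<1 .
\]
The compact sets $Y_n$ decrease to $Y_\infty$, so this cover also covers $Y_\ell$ for some $\ell$.

Let $x\in Y_{n+\ell}$. Then $f^j(x)\in Y_\ell$ for $0\leq j\leq n$. Choose $i_1$ with $x\in B^{i_1}$, then $i_2$ with $f^{n_{i_1}}(x)\in B^{i_2}$, and continue until $n_{i_1}+\dots+n_{i_q}\geq n$ for the first time. Every sequence $(i_1,\dots,i_q)$ obtained this way has total length less than $n+n_*$, where $n_*=\max_in_i$. The number of such sequences is therefore at most
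\[
e^{\tau(n+n_*)}\sum_{q\geq1}S^q=Ce^{\tau n}.
\]

Two points with the same sequence stay within distance less than $2r$ at the times $0,\dots,n$. Thus $Y_{n+\ell}$ is covered by at most $Ce^{\tau n}$ balls $B_n(x,2r)$ with $x\in Y_n$. On $Y_{n+\ell}$ we have $(f^{n+\ell})^*\omega\leq L^{2\ell}(f^n)^*\omega$. Theorem \ref{thm:gibbs} now gives
\[
c\rho^{n+\ell}\leq V_{n+\ell}(Y_{n+\ell})\leq L^{2\ell}\,CQ\,e^{(\tau+\eps)n}
\quad\text{for all }n\geq 1.
\]
This is impossible, because $\tau+\eps<\log\rho$. Hence $m_{\tau,r}(Y_\infty)\geq1$, and so $\htop(f|_{Y_\infty})\geq\tau$. Letting $\tau$ increase to $\log\rho$ completes the proof.

\begin{thebibliography}{DDG10}

\bibitem[ACW21]{ACW} A. Avila, S. Crovisier, and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. \textbf{379} (2021).

\bibitem[BD05]{BD05} E. Bedford and J. Diller, \emph{Energy and invariant measures for birational surface maps}, Duke Math. J. \textbf{128} (2005).

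\bibitem[Bow73]{Bow} R. Bowen, \emph{Topological entropy for noncompact sets}, Trans. Amer. Math. Soc. \textbf{184} (1973).

\bibitem[Buf11]{Buf} X. Buff, \emph{Courants dynamiques pluripolaires}, Ann. Fac. Sci. Toulouse Math. \textbf{20} (2011).

\bibitem[CD23]{CD23} V. Climenhaga and J. Day, \emph{Equilibrium measures for two-sided shift spaces via dimension theory}, arXiv:2309.11410.

\bibitem[CD26]{CD26} V. Climenhaga and J. Day, \emph{Every finite horizon Sinai billiard map has a unique measure of maximal entropy}, arXiv:2604.25881.

\bibitem[DDG10]{DDG} J. Diller, R. Dujardin, and V. Guedj, \emph{Dynamics of meromorphic maps with small topological degree III: geometric currents and ergodic theory}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{43} (2010).

\bibitem[DF01]{DF} J. Diller and C. Favre, \emph{Dynamics of bimeromorphic maps of surfaces}, Amer. J. Math. \textbf{123} (2001).

\bibitem[DNT17]{DNT} T.-C. Dinh, V.-A. Nguy\^en, and T. T. Truong, \emph{Growth of the number of periodic points for meromorphic maps}, Bull. Lond. Math. Soc. \textbf{49} (2017).

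\bibitem[DS04]{DS} T.-C. Dinh and N. Sibony, \emph{Regularization of currents and entropy}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{37} (2004).

\bibitem[Duj06]{Duj} R. Dujardin, \emph{Laminar currents and birational dynamics}, Duke Math. J. \textbf{131} (2006).

\bibitem[GS64]{GS} E. S. Golod and I. R. Shafarevich, \emph{On the class field tower}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{28} (1964).

\bibitem[Gro03]{Gro} M. Gromov, \emph{On the entropy of holomorphic maps}, Enseign. Math. \textbf{49} (2003).

\bibitem[Gue05]{Gue} V. Guedj, \emph{Entropie topologique des applications m\'eromorphes}, Ergodic Theory Dynam. Systems \textbf{25} (2005).

\bibitem[JR18]{JR} M. Jonsson and P. Reschke, \emph{On the complex dynamics of birational surface maps defined over number fields}, J. Reine Angew. Math. \textbf{744} (2018).

\bibitem[Kat80]{Kat} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{51} (1980).

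\bibitem[KM95]{KM} A. Katok and L. Mendoza, \emph{Dynamical systems with nonuniformly hyperbolic behavior}, supplement to A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge University Press, 1995.

\bibitem[Xie15]{Xie} J. Xie, \emph{Periodic points of birational transformations on projective surfaces}, Duke Math. J. \textbf{164} (2015).

\bibitem[Yom87]{Yom} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. \textbf{57} (1987).

\end{thebibliography}

\end{document}
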